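# Roughness Exponent 1/2 and Cube-Root Fluctuations in Ballistic Deposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study standard ballistic deposition on $\mathbb Z$. For a flat substrate, we prove that the interface seen from the origin converges in law, that height differences over a distance $x$ have the KPZ order $x^{1/2+o(1)}$, and that the height fluctuates by at least $t^{1/4-o(1)}$. For tilted substrates we obtain the KPZ exponents $1/3$ and $2/3$: they are upper bounds at almost every tilt in an open interval, and they are exact after averaging over any subinterval. No curvature or integrability is assumed. The results for tilted substrates also cover one-sided ballistic deposition. The proofs rest on inserting an extra column along a competition interface.

## 1. Introduction and main results

In ballistic deposition, unit blocks fall on the sites of $\mathbb Z$ and attach to the growing cluster at their first point of contact, possibly sideways. The model goes back to Vold [24], and since the simulations of Family and Vicsek [11] it has been a basic example of a rough interface. Its height obeys a law of large numbers [21, 22]. Its fluctuations are expected to be those of the KPZ class [15]. In terms of exponents, this means the following.

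1. At large times, height differences over a distance $x$ are of order $x^{1/2}$.
2. The height at time $t$ fluctuates by $t^{1/3}$.
3. The optimal paths that determine this height wander by $t^{2/3}$.

For the standard model, none of these exponents has been established. The best bounds on the variance of the height are $c\log t$ from below, due to Penrose [21], and $Ct$ from above, due to Sudijono [23]. Chatterjee [8] constructed a stationary law for the height differences.

More is known for variants. Chatterjee [9] proved a sublinear variance bound for a synchronous model with random block sizes, and heavy-tailed blocks are treated in [10]. Groisman, Ramírez, Saglietti and Zaninovich [12] proved Tracy–Widom fluctuations for the one-sided model in columns $k=o(t^{3/7}(\log t)^{-6/7})$. Their method compares the model with Brownian last passage percolation. They point out that they could not make such a comparison for the standard model.

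In solvable models, the exponent $1/3$ follows from diffusive height differences and curvature [3]. Negative correlation has been proposed as a route to diffusivity in general last passage percolation [1, 6]. Recent results for non-solvable percolation models include regularity of limit shapes [14, 20] and power savings in the variance under rotational invariance [2, 5].

In this article we prove prediction 1 for standard ballistic deposition. We prove predictions 2 and 3 in a form averaged over the tilt of the substrate.

Place independent rate-one Poisson processes of *marks* on the columns $\mathbb R_{>0}\times\{x\}$, $x\in\mathbb Z$. At a mark $(t,x)$, set
$$h(t,x)=\max_{e\in\{-1,0,1\}}\{h(t^-,x+e)+w(e)\},$$
where $w(0)=1$ and $(w(-1),w(1))$ is one of $(0,0)$, $(1,1)$, $(-\infty,1)$. The first two choices are the *standard rules*, with sticking at sides and at corners respectively. The third is the mirror image of the one-sided rule of [12].

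Let $h_\lambda$ be the process started from $h_\lambda(0,x)=\lambda x$, so that $\lambda=0$ is the flat substrate. The velocity $v(\lambda)=\lim_{t\to\infty}\mathbb Eh_\lambda(t,0)/t$ is a convex Lipschitz function of the *tilt* $\lambda$. Define
$$\mathcal T=\{\lambda:\ v\text{ is affine neither on }(-\infty,\lambda]\text{ nor on }[\lambda,\infty)\}.$$

**Proposition 1.1.** *The set $\mathcal T$ is a nonempty open interval on which $v$ is strictly convex. For both standard rules, $0\in\mathcal T$.*

### 1.1. Roughness

Our first result applies in particular to the standard models on a flat substrate.

**Theorem 1.2.** *Let $\lambda\in\mathcal T$.*

*(i) As $t\to\infty$, the process $(h_\lambda(t,x)-h_\lambda(t,0))_{x\in\mathbb Z}$ converges in distribution.*

*(ii) For every $q\ge2$ and $\varepsilon>0$ there is $x_0$ such that, for all $x\ge x_0$ and $t\ge x^2$,*
$$x^{1/2-\varepsilon}\le\|h_\lambda(t,x)-h_\lambda(t,0)-\lambda x\|_q\le x^{1/2+\varepsilon}.$$
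*The upper bound holds for all $t\geq 0$, and both bounds hold for the limit in (i).*

### 1.2. Longitudinal fluctuations

Let $\sigma_\lambda(t)$ be the standard deviation of $h_\lambda(t,0)$.

**Theorem 1.3.**

*(i) For every $\lambda\in\mathbb R$ there are $c,C>0$ such that, for all large $t$ and all $m\in\mathbb R$,*
$$\mathbb P\big(|h_\lambda(t,0)-m|>t^{1/4}(\log t)^{-C}\big)\ge c.$$

*(ii) For almost every $\lambda\in\mathcal T$ and every $q\ge1$,*
$$\|h_\lambda(t,0)-tv(\lambda)\|_q\le t^{1/3+o(1)}.$$

*(iii) For every compact interval $J\subset\mathcal T$ of positive length,*
$$\Big(\int_J\sigma_\lambda(t)^3\,d\lambda\Big)^{1/3}=t^{1/3+o(1)}.$$

### 1.3. Transversal fluctuations

We use the usual last passage representation [12, 21]. A *path* is a càdlàg function $\pi:[s,t]\to\mathbb Z$ together with a finite set of *used* marks of the form $(u,\pi(u^-))$, $s<u\le t$. It jumps only at used marks, and by at most one site. Write $w_\lambda(e)=w(e)+\lambda e$. The weight of $\pi$ is
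$$H_\lambda(\pi)=\sum_{\text{used marks}}w_\lambda\big(\pi(u)-\pi(u^-)\big).$$
Paths of weight $-\infty$ are discarded.

Let $\xi^\lambda_{s,t}(x)$ be the largest weight of a path on $[s,t]$ that starts at $x$. A maximizer is a *$\lambda$-geodesic*. Unwinding the update rule and reversing time gives
$$(h_\lambda(t,x)-\lambda x)_{x\in\mathbb Z}\overset d=(\xi^\lambda_{0,t}(x))_{x\in\mathbb Z}.$$

Let $v'$ be the right derivative of $v$. Define $W_\lambda(t)$ as the supremum of $|\gamma(s)-sv'(\lambda)|$ over $s\le t$ and over all $\lambda$-geodesics $\gamma$ on $[0,t]$ from $0$.

**Theorem 1.4.** *For almost every $\lambda\in\mathcal T$ and every $q\geq 1$, we have $\|W_\lambda(t)\|_q\le t^{2/3+o(1)}$. For every compact interval $J\subset\mathcal T$ of positive length,*
$$\Big(\int_J(\mathbb EW_\lambda(t))^{3/2}\,d\lambda\Big)^{2/3}=t^{2/3+o(1)}.$$

These results fall short of the full KPZ conjecture. We do not identify a limit law, prove that $\mathcal T=\mathbb R$, or obtain the exponent $1/3$ at a prescribed tilt. On the flat substrate, the growth exponent is now known to lie between $1/4$ and $1/2$. For the standard rules, the upper bounds $1/3$ and $2/3$ would hold there if $v(\theta)-v(0)=O(\theta^2)$; see Proposition 2.6.

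**Organization of the paper.** Section 2 outlines the proofs. Section 3 contains preliminary estimates. Section 4 constructs the insertion coupling, and Section 5 bounds height differences between neighboring columns. Sections 6, 7 and 8 prove Theorems 1.3, 1.2 and 1.4 respectively.

## 2. Outline of the proofs

We first fix some conventions. Tilts range over a fixed compact set, all estimates are uniform over it, and the tilt is often dropped from the notation. We write
$$F_t=\xi_{0,t}(0),\qquad\Delta_t(x)=\xi_{0,t}(x)-\xi_{0,t}(0),\qquad I_\theta(\lambda)=[\lambda-\theta,\lambda+\theta].$$
Let $\nu=v''$, a finite measure, and put $\nu_\theta(\lambda)=\nu(I_\theta(\lambda))$. Let $p(t)=(\log t)^{-C_0}$, where $C_0$ is a sufficiently large constant.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(t^{-K})$ for every $K$. We write $X\prec Y$ if $\|X\|_q=O(t^\varepsilon Y)$ for all $q\ge1$ and $\varepsilon>0$.

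The probability that some path of duration $u$ from, or to, a given point uses $n$ marks is at most $(3u)^n/n!$. Hence such paths of duration at most $t$ use at most $20t$ marks w.o.p., and all variables below have polynomially bounded moments. For $Y\ge1$, the relation $X\prec Y$ therefore says that $|X|\le t^\varepsilon Y$ w.o.p. for every $\varepsilon>0$. It is preserved under maxima of polynomially many variables.

Two paths that change order must meet, and their continuations can then be exchanged. We use two correlation inequalities for Poisson processes. By the Harris inequality, increasing events are positively correlated [17]. By the BK inequality, the probability that $k$ disjoint finite sets of marks each guarantee an increasing event $A$ is at most $\mathbb P(A)^k$ [7].

The main construction is the following. When two sources compete, their territories are separated by an interface that optimal paths need not cross. We insert a fresh column along this interface. The new environment is again Poisson, and the sources are one site further apart. No optimal weight decreases, and a gain can arise when the two sources are nearly tied.

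This adapts Liggett's coupling for spread-out initial sets in the contact process [18, Chapter VI, §1]. The idea that a translation is felt only where two paths meet was suggested by the work of Gu and Quastel on the KPZ equation [13].

We apply the construction in three ways. For the first, let $M_x$ be the event that some geodesics on $[0,t]$ from $0$ and from $x$ meet. Let $\Gamma$ be the largest *cliff* $|\xi_{s,t}(y\pm1)-\xi_{s,t}(y)|$, over all points $(s,y)$ with $s\le t$ that can be reached from $(0,0)$ or $(0,x)$.

**Proposition 2.1.** *For $x\ge1$ and even $q\ge2$,*
$$0\le\mathbb E\Delta_t(x+1)^q-\mathbb E\Delta_t(x)^q\le q^2\,\mathbb E\big[\Gamma^2(|\Delta_t(x)|+\Gamma)^{q-2}\big].\tag{2.1}$$
*For large $t$,*
$$\mathbb E\Delta_t(x+1)^2-\mathbb E\Delta_t(x)^2\ge p(t)\,\big(\mathbb P(M_x)-1/t\big).\tag{2.2}$$

The second application shows that small fluctuations force near-optimal paths to start close together. Let $\zeta(y)$ be the largest weight of a path on $[0,t]$ that ends at $y$. Given $m\in\mathbb R$ and $R\ge1$, let $\mathcal S_y$ be the set of starting points of such paths with weight at least $m-3R$.

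**Proposition 2.2.** *For large $t$, we have $\mathbb E[\operatorname{diam}\mathcal S_0;\ \zeta(0)\le m+R]\le CR^2/p(t)$.*

The third application concerns the velocity $v_L$ of the model whose marks are $L$-periodic in space, $L\ge5$. Part (c) is a one-sided form of the finite-size correction predicted by Krug and Meakin [16].

**Proposition 2.3.**

*(a) We have $v_L\le v_{L+1}\le v$ and $tv_L\le\mathbb E\max_{0\le x<L}\xi_{0,t}(x)$.*

*(b) Suppose that $W_\lambda(t)<L/2$ w.o.p., and let $\gamma$ be a $\lambda$-geodesic on $[0,t]$ from $0$. For large $t$,*
$$tv_L(\mu)\ge\mathbb EF^\lambda_t+(\mu-\lambda)\mathbb E\gamma(t)-1/t.$$

*(c) Suppose that $L$ is large, $1/L\le\theta\le1$, and $v-v_L\le\theta\nu_\theta(\lambda)/4$ on $I_{3\theta}(\lambda)$. For every $K$,*
$$\int_{I_{3\theta}(\lambda)}(v_{2L}-v_L)\,d\mu\ge\frac{p(L)}L\,\nu_\theta(\lambda)-O(L^{-K}).$$

To use (2.1) we must control the cliffs. This is a difficulty specific to ballistic deposition: a single block can raise a column by an arbitrarily large amount. Proposition 2.3 will show that the support of $\nu$ has no isolated points. Comparison with a long sequence of other tilts then gives the following bound.

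**Proposition 2.4.** *On compact subsets of $\mathcal T$, we have $\Gamma\prec1$ uniformly in $x$.*

**Corollary 2.5.** *On compact subsets of $\mathcal T$, we have $\|\Delta_t(x)\|_q\le C_{q,\varepsilon}(1+t)^\varepsilon\sqrt x$ for all $t\geq0$ and $x\ge1$.*

*Proof.* Take $q$ even, and put $m_x=\|\Delta_t(x)\|_q$ and $G=\sup_x\|\Gamma\|_q$. Then $m_1\le G$. By (2.1) and Hölder's inequality,
$$m_{x+1}^q\le m_x^q+q^2G^2(m_x+G)^{q-2}.$$
Induction gives $m_x\le C_qG\sqrt x$. ∎

Corollary 2.5 bounds the fluctuations by the square root of the wandering. Convexity bounds the wandering in terms of the fluctuations. Iterating the two bounds gives our last intermediate result.

**Proposition 2.6.** *Let $1/t\le\theta\le1$, and let $I_\theta(\lambda)$ lie in a fixed compact subset of $\mathcal T$. Put*
$$\Sigma=\theta^{-1}+\sqrt{t\nu_\theta(\lambda)}.$$
*Uniformly in $\theta$, $\lambda$ and $\mu\in I_{\theta/2}(\lambda)$, we have $F_t^\mu-tv(\mu)\prec\Sigma$ and $W_\mu(t)\prec\Sigma^2$.*

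This yields the upper bounds in Theorems 1.3 and 1.4. The matching lower bounds come from Proposition 2.3.

## 3. Preliminaries

Given $f:\mathbb Z\to[-\infty,\infty)$, define the *value* of a path on $[0,s]$ as $f(\pi(0))+H(\pi)$. The *profile* $g_s(y)$ is the largest value of a path that ends at $(s,y)$. At a mark in column $x$, the profile $g$ is replaced by $g^x$, where
$$g^x(x+e)=\max\{g(x+e),\ g(x)+w_\lambda(e)\},\qquad e\in\{-1,0,1\},$$
and other sites are unchanged. For $f$ periodic, or finite at only finitely many sites, set
$$\Phi_u(f)=\mathbb E\max_yg_u(y)=\mathbb E\max_x\{f(x)+\xi_{0,u}(x)\}.$$

We need a diffusive bound at every tilt. As in [23], it comes from monotonicity.

**Lemma 3.1.** *We have $\mathbb EF_s\le sv$ and $\|F_s-sv\|_q\le C_{q,\varepsilon}(1+s)^{1/2+\varepsilon}$.*

*Proof.* Restarting from the endpoint of a geodesic shows that $\mathbb EF_s$ is superadditive. Hence $v$ exists and $\mathbb EF_s\le sv$. The same holds in the periodic model. By monotonicity in $s$, it suffices to prove the second bound at large integer times $n$.

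Work first with period $L=n^2$. The expected increase of $\max g$ in one unit of time is at most $b=C\log L$, so $0\le\Phi_{u+1}-\Phi_u\le b$. We always have $g_1\ge f$, and $g_1\ge f^x$ with probability at least $1/2$. Therefore
$$0\le\Phi_u(f^x)-\Phi_u(f)\le2b.$$

For fixed $u$, the increasing process $s\mapsto\Phi_u(g_s)$ thus has jumps of size at most $2b$. Its expected increase during the unit of time after any stopping time is at most $b$. By the strong Markov property, its increase over a unit interval exceeds $4bi$ with probability at most $2^{-i}$.

It follows that the martingale $\Phi_{n-j}(g_j)$, $0\le j\le n$, has increments bounded by $C_qb$ in $L^q$. Take $f=0$ on $L\mathbb Z$ and $f=-\infty$ elsewhere. Under the natural coupling, $\max g_n=F_n$ w.o.p. Burkholder's inequality gives
$$\|F_n-\mathbb EF_n\|_q\le C_q\sqrt n\log n.$$

Finally, $F_{2n}\le F_n+\max_{|x|\le20n}\xi_{n,2n}(x)$ w.o.p. Hence $\mathbb EF_{2n}\le2\mathbb EF_n+C_\varepsilon n^{1/2+\varepsilon}$. Summing over the scales $2^in$ gives $nv-\mathbb EF_n\le C_\varepsilon n^{1/2+\varepsilon}$. ∎

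**Lemma 3.2.** *Fix $A,\varepsilon>0$. Let $T\le t^A$, $S\ge1$ and $0<\theta\le1$. Suppose that $F_s^\mu-sv(\mu)\prec S$ for $s\le T+2$ and $\mu\in\{\lambda,\lambda\pm\theta\}$.*

*Then w.o.p. the following holds for all $s_0\in[0,t^A]$, $|y|\le t^A$ and $0\le u\le T$. For these three tilts,*
$$|\xi^\mu_{s_0,s_0+u}(y)-uv(\mu)|\le t^\varepsilon S.\tag{3.1}$$
*Moreover, every $\lambda$-geodesic $\gamma$ on $[s_0,s_0+u]$ from $y$ satisfies, for $0\le s\le u$,*
$$sv'(\lambda-\theta)-3t^\varepsilon S/\theta\le\gamma(s_0+s)-y\le sv'(\lambda+\theta)+3t^\varepsilon S/\theta.\tag{3.2}$$
*In particular, $W_\lambda(T)\prec T\nu_\theta(\lambda)+S/\theta$.*

*Proof.* A union bound gives (3.1) at integer times. It extends to real times because $\xi$ is monotone in the time interval.

Let $\pi$ be the part of $\gamma$ up to time $s_0+s$. Applying (3.1) to $\gamma$ and to its remaining part gives $H_\lambda(\pi)\ge sv(\lambda)-2t^\varepsilon S$. On the other hand,
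$$H_\lambda(\pi)\pm\theta\,(\gamma(s_0+s)-y)=H_{\lambda\pm\theta}(\pi)\le sv(\lambda\pm\theta)+t^\varepsilon S.$$
Subtract the two bounds and use the convexity of $v$. ∎

The last lemma is the standard comparison for crossing paths.

**Lemma 3.3.** *If a $\lambda$-geodesic on $[s,t]$ from $y$ meets a $\mu$-geodesic on $[s,t']$ from $x$, then*
$$\xi^\lambda_{s,t}(y)-\xi^\lambda_{s,t}(x)+\lambda(y-x)\le\xi^\mu_{s,t'}(y)-\xi^\mu_{s,t'}(x)+\mu(y-x).$$

*Proof.* Let $a$ and $b$ be the untilted weights of the paths from $x$ and from $y$ up to a meeting point. Exchanging continuations shows that the left side is at most $b-a$ and the right side is at least $b-a$. ∎

## 4. Inserting a column: proofs of Propositions 2.1–2.3

### 4.1. The coupling

Fix $f$, and write $\omega$ for the marks. We define a *cut* $Z_s$, with $Z_0=0$. At time $s$, the sites $x\le Z_s$ are on the *left* and the others are on the *right*. Whenever a mark strictly raises $g$ at a neighboring site, that site takes the side of the marked column. This moves the cut by at most one step.

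A path *crosses* at a mark if its side changes there. Induction on the marks gives:
$$\text{if }g_s(y)>-\infty,\text{ then }g_s(y)\text{ is attained by a path that never crosses.}\tag{4.1}$$

Put $\iota_s(x)=x+\mathbf 1_{\{x>Z_s\}}$. The only site missed by $\iota_s$ is the *spare site* $Z_s+1$. We build a new environment $\omega'$ from two ingredients:

- each mark $(s,x)$ of $\omega$ gives a mark $(s,\iota_{s^-}(x))$;
- each ring $s$ of an independent rate-one *spare clock* gives a mark $(s,Z_{s^-}+1)$.

At every time, clocks are assigned to columns by a predictable bijection. Hence $\omega'$ has the same law as $\omega$.

Define $\hat g_s$ by $\hat g_s\circ\iota_s=g_s$ and $\hat g_s(Z_s+1)=-\infty$. Let $g'$ be the profile generated from $\hat g_0$ by $\omega'$.

To obtain strict gains, we need spare rings immediately after a given mark. Divide $[0,t]$ into $\lceil t\rceil$ equal *slots*. Within a slot, link two marks if their columns are at distance at most two, and call the components *clusters*. The number of marks in the cluster at a given column has an exponential tail.

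Let $\mathcal G$ record, for each slot, the number of marks in each column and the time order within each cluster. Marks in different clusters of a slot act on disjoint sets of sites, so their updates of values and sides commute. View paths as sequences of used marks and steps. Then $\mathcal G$ determines the paths, their weights, their meetings and their crossings. All choices of paths in this section are made $\mathcal G$-measurably.

Fix an integer $n\ge1$ with $n-1+w_\lambda(1)\ge2$. Call a mark *lucky* if its slot contains exactly $n$ spare rings, all falling after that mark and before the next mark of its cluster, if there is one. Given $\mathcal G$, the times in a cluster are uniform order statistics. So a mark in a cluster of size $k$ satisfies
$$\mathbb P(\text{lucky}\mid\mathcal G)\ge c\binom{k+n}{n}^{-1}.\tag{4.2}$$

Let $g^-$ and $g^+$ be the profiles generated by paths starting on the left and on the right respectively. Let $\Omega_y$ be the event that all paths to $(t,y)$ stay within distance $t^2$ of $y$, and that all clusters within distance $t^2+1$ of $y$ have at most $(\log t)^2$ marks. This event holds w.o.p. and does not depend on $f$.

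**Lemma 4.1.**

*(a) Suppose that a path $\pi$ on $[0,t]$ has exactly $N$ crossings, all from left to right and all at lucky marks. Then*
$$g'_t(\iota_t(\pi(t)))\ge f(\pi(0))+H(\pi)+2N.$$
*In particular, $g'_t\circ\iota_t\ge g_t$.*

*(b) For large $t$, on the event $\Omega_y\cap\{0<g_t^+(y)-g_t^-(y)\le1\}$,*
$$\mathbb P\big(g'_t(\iota_t(y))\ge g_t(y)+1\mid\mathcal G\big)\ge p(t).$$

*Proof.* (a) Between crossings, $s\mapsto\iota_s(\pi(s))$ is a path in $\omega'$ with the same steps as $\pi$.

Consider a crossing from left to right at time $s$, and let $k=Z_{s^-}$. There are two possibilities. Either $\pi$ jumps from $k$ to $k+1$ and the cut stays, or $\pi$ stays at $k$ and a mark in column $k+1$ moves the cut to $k-1$. In both cases $\pi(s)=Z_s+1$. So the image path, continued through time $s$, is at the spare site.

The columns $Z_s$ and $Z_s+1$ are within distance two of the lucky mark. They therefore receive no mark until all $n$ spare rings have occurred. During this time neither $\pi$ nor the cut moves, and $\pi$ collects no weight. The image path uses the first $n-1$ rings without moving and jumps right at the last one. It is then at the image of $\pi$, having gained $n-1+w_\lambda(1)\ge2$.

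The last assertion follows from (4.1).

(b) By (4.1), the site $y$ is on the right at time $t$. Take a path attaining $g_t^-(y)$. Its last crossing is from left to right. Replace the part before that crossing by an optimal path that never crosses. The resulting path has value at least $g_t(y)-1$ and exactly one crossing. Apply (a) and (4.2). ∎

The construction is local, so it also applies when $\omega$ and $f$ are $L$-periodic. The cuts are then at $Z_s+L\mathbb Z$, the side of a site is the strip between consecutive cuts that contains it, and one spare site is inserted in each period. The environment $\omega'$ is $(L+1)$-periodic. Statements (4.1), (4.2) and Lemma 4.1(a) are unchanged.

### 4.2. Proof of Proposition 2.1

Take $f(0)=0$, $f(x)=r$, and $f=-\infty$ elsewhere. Then
$$Q(r):=\mathbb E\max g'_t-\mathbb E\max g_t=\mathbb E(\Delta_t(x+1)+r)^+-\mathbb E(\Delta_t(x)+r)^+.$$
Lemma 4.1(a) gives $Q\ge0$. Both increments have mean zero, so
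$$\mathbb E\Delta_t(x+1)^q-\mathbb E\Delta_t(x)^q=q(q-1)\int_{\mathbb R}r^{q-2}Q(r)\,dr.\tag{4.3}$$

*Lower bound.* On $M_x$, the two sources have a common optimal endpoint $y$. At this point $g_t(y)=\max g_t$ and $g_t^+(y)-g_t^-(y)=\Delta_t(x)+r$. Outside an event of probability at most $1/t$, Lemma 4.1(b) therefore applies for all $r$ in an interval of length one. Integrating in $r$ and using (4.3) gives (2.2).

*Upper bound.* By (4.3), it suffices to prove
$$Q(r)\le\mathbb E\big(\Gamma-|\Delta_t(x)+r|\big)^+.\tag{4.4}$$
Let $\Theta(s)=\mathbb E\Phi_{t-s}(\hat g_s)$, so that $Q(r)=\Theta(0)-\Theta(t)$. The backward equation $\partial_u\Phi_u(f)=\sum_y[\Phi_u(f^y)-\Phi_u(f)]$ gives
$$-\Theta'(s)=\mathbb E\sum_y\Big[\Phi_{t-s}\big((\hat g_s)^{\iota_s(y)}\big)-\Phi_{t-s}\big(\widehat{g_s^{\,y}}\big)\Big].\tag{4.5}$$
Here the last hat refers to the updated cut. A mark at the spare site contributes nothing, since the value there is $-\infty$.

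The two profiles in each term agree unless $y\in\{Z_s,Z_s+1\}$. In that case, the mark offers a new value to the site across the cut. The first profile keeps both the offered value and the old one, on adjacent sites. The second discards the smaller of the two, which we call $\ell$. So they differ only at the new spare site, where the first equals $\ell$ and the second equals $-\infty$. Note that $\ell$, when finite, is the value of a path that crosses at this mark.

By the Mecke formula [17], the integral of (4.5) is the expectation of a sum over marks. In the term for a mark at time $s$, we may compute $\Phi_{t-s}$ using the actual future $\xi_{s,t}$, or any translate of it.

Define
$$G_s^-=\max_{y\le Z_s}\{g_s(y)+\xi_{s,t}(y)\},\qquad G_s^+=\max_{y>Z_s}\{g_s(y)+\xi_{s,t}(y)\}.$$
By (4.1), both are nonincreasing in $s$. Their maximum is the constant $G=\max g_t$.

Suppose that the crossing is from left to right. The crossing path is then at $Z_s+1$, so $\ell+\xi_{s,t}(Z_s+1)\le G^-_{s^-}$. The corresponding term is
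$$\Big(\ell+\xi_{s,t}(Z_s+1)-\max\Big\{G_s^-,\ \max_{y>Z_s}\big[g_s(y)+\xi_{s,t}(y+1)\big]\Big\}\Big)^+.$$
The innermost maximum is at least $G_s^+-\Gamma$. Hence the term is at most
$$\big(G^-_{s^-}-\max\{G^-_s,\ G-\Gamma\}\big)^+=(G^-_{s^-}-G+\Gamma)^+-(G^-_s-G+\Gamma)^+.$$
For a crossing from right to left, use the translate $\xi_{s,t}(\cdot-1)$. This gives the same bound with $G^+$ in place of $G^-$.

These bounds telescope. Since one of $G_t^\pm$ equals $G$, their sum is at most
$$(G_0^--G+\Gamma)^++(G_0^+-G+\Gamma)^+-\Gamma=\big(\Gamma-|G_0^+-G_0^-|\big)^+.$$
As $G_0^+-G_0^-=\Delta_t(x)+r$, this proves (4.4). ∎

### 4.3. Proof of Proposition 2.2

Take $f=r\mathbf 1_{\{x>0\}}$ and $\phi(u)=\min\{(u-m+3R)^+,\ 4R+2\}$. Since $\hat g_0\le f$, the profile $g'_t$ is dominated by a copy of $g_t$. Also, $\iota_t$ maps $[-k,k]$ injectively into $[-k,k+1]$. Taking $k=\lceil t^2\rceil$, we obtain
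$$\sum_{|y|\le k}\mathbb E\big[\phi(g'_t(\iota_t(y)))-\phi(g_t(y))\big]\le\mathbb E\phi(g_t(k+1))\le4R+2.\tag{4.6}$$
By Lemma 4.1(a), every difference in the sum is nonnegative.

Let $E_y$ be the event that $\zeta(y)\le m+R$ and $\min\mathcal S_y\le0<\max\mathcal S_y$. On $E_y$, both $g_t^-(y)$ and $g_t^+(y)-r$ lie in $[m-3R,m+R]$. So the condition $0<g_t^+(y)-g_t^-(y)\le1$ holds for $r$ in a unit subinterval of $[-4R,4R+1]$. For such $r$, increasing $g_t(y)$ by one increases $\phi(g_t(y))$ by one.

Integrate (4.6) over $r\in[-4R,4R+1]$ and apply Lemma 4.1(b). This gives
$$p(t)\sum_{|y|\le k}\mathbb P(E_y\cap\Omega_y)\le(8R+1)(4R+2).$$
By translation invariance, the sum equals $\mathbb E[\operatorname{diam}\mathcal S_0;\ \zeta(0)\le m+R]+o(1)$. ∎

### 4.4. Proof of Proposition 2.3

Write $\xi^{(L)}$ and $F^{(L)}$ for the periodic versions of $\xi$ and $F$.

*(a)* Let $f$ vanish on $k$ consecutive sites in each period and equal $-\infty$ elsewhere. Place the cut at the end of this block. By Lemma 4.1(a), $\mathbb E\max_{0\le x<k}\xi^{(L)}_{0,t}(x)$ is nondecreasing in $L\ge k$. Its limit is the same quantity on $\mathbb Z$.

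Taking $k=1$ gives $v_L\le v_{L+1}\le v$. For $k=L$, the periodic quantity is subadditive in $t$, and hence at least $tv_L$. This gives the second claim.

*(b)* The strip $\{(s,x):|x-sv'(\lambda)|<L/2\}$ contains at most $L$ consecutive sites at each time. We can therefore couple the periodic and nonperiodic marks to agree on it. Then $F_t^{(L)}$ at tilt $\mu$ is w.o.p. at least $H_\mu(\gamma)=F_t^\lambda+(\mu-\lambda)\gamma(t)$. Now use $\mathbb EF_t^{(L)}\le tv_L$.

*(c)* Work in the periodic model at a tilt $\mu$ with $\mu L\notin\mathbb Z$. Take $f=0$ on $L\mathbb Z$ and $f=-\infty$ elsewhere. Let $\gamma$ be a $\mu$-geodesic from $0$ that never crosses, and let $\gamma'$ be a $(\mu+1/L)$-geodesic from $0$. Put
$$N=\lfloor(\gamma'(t)-\gamma(t))/L\rfloor\ge0.$$
Let $0=s_0<s_1<\dots<s_N$ be the times at which $\gamma'$ first meets $\gamma,\gamma+L,\dots,\gamma+NL$.

The pieces $\gamma_j$ and $\gamma'_j$ of the two paths on $[s_{j-1},s_j]$ have the same endpoints modulo $L$, and their displacements differ by $L$. So either piece can be substituted for the other. Optimality of $\gamma'$ gives
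$$H_\mu(\gamma'_j)\ge H_\mu(\gamma_j)-1.\tag{4.7}$$

We claim that $\gamma'_j$ crosses exactly once, from left to right. Let $\pi$ follow $\gamma$ until time $s_{j-1}$ and then a translate of $\gamma'_j$. Its deficit
$$d(s)=g_s(\pi(s))-H_\mu(\pi|_{[0,s]})$$
is nondecreasing and starts at $0$. By (4.7), it ends at most at $1$.

When $\pi$ is $i$ strips to the right of $\gamma$, (4.1) shows that $d(s)\in\mathbb Z-i\mu L$. Let $\alpha\in(0,1)$ be the fractional part of $\mu L$. Then a crossing to the right increases $d$ by at least $1-\alpha$, and a crossing to the left increases it by at least $\alpha$. The net number of crossings to the right is one. A crossing to the left would therefore force $d\ge2(1-\alpha)+\alpha>1$. This proves the claim.

Now substitute $\gamma'_j$ for $\gamma_j$ exactly when its crossing mark is lucky. By (4.7) and Lemma 4.1(a), each substitution gives a net gain of at least one in $\omega'$. The expected number of marks per period that lie in clusters larger than $(\log L)^2$ is $O(tL^{-K})$. So (4.2) gives
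$$\mathbb EF_t^{(L+1)}-\mathbb EF_t^{(L)}\ge c(\log L)^{-2n}\,\mathbb EN-O(tL^{-K}).$$

For almost every tilt, the endpoint of a geodesic is the derivative of $F_t^{(L)}$ in the tilt. Integrate over $\mu\in[a,b]=I_{3\theta}(\lambda)$, divide by $t$, and let $t\to\infty$. We obtain
$$\int_a^b(v_{L+1}-v_L)\ge\frac{c(\log L)^{-2n}}L\Big[\int_b^{b+1/L}v_L'-\int_a^{a+1/L}v_L'\Big]-O(L^{-K}).$$

Compare the slopes of $v_L$ and $v$ on $[\lambda+\theta,\lambda+2\theta]$ and on $[\lambda-2\theta,\lambda-\theta]$. By convexity and the hypothesis, the bracket is at least $\nu_\theta(\lambda)/(2L)$. By (a), the hypothesis also holds for every period larger than $L$. Summing over the periods $L,\dots,2L-1$ proves (c). ∎

## 5. Cliffs: proof of Proposition 2.4

**Lemma 5.1.** *The support of $\nu$ is nonempty and has no isolated points.*

*Proof.* Consider the path that never moves and the path that always jumps right. They show that $v(\lambda)\ge\max\{1,\lambda\}$, so $v$ is not affine.

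Suppose that $\nu(\{\lambda\})=\kappa>0$ and that $\nu$ has no other mass in $I_{4\delta}(\lambda)$. By Lemmas 3.1 and 3.2, $W_{\lambda\pm2\delta}(t)\prec t^{1/2}$. Apply Proposition 2.3(b) to geodesics of these two tilts, with $L=\lceil t^{0.55}\rceil$. Since $v$ is affine on each side of $\lambda$, we get $v-v_L\le t^{-0.45}$ throughout $I_{4\delta}(\lambda)$.

Proposition 2.3(c) now applies with $\theta=4t^{-0.45}/\kappa$. Its left side is $O(t^{-0.9})$ and its right side is $t^{-0.55-o(1)}$. This is a contradiction. ∎

We turn to the proposition. Let $\lambda$ range over a compact subset of $\mathcal T$, and abbreviate $\xi_s=\xi^\lambda_{s,t}$. Say that $\mathcal C(\mu,\alpha)$ holds if, for each fixed $B$, w.o.p.
$$\xi_s(y)-\xi_s(x)\le(\mu-\lambda)(y-x)+t^\alpha\qquad\text{for all }s\le t\text{ and }-Bt\le x<y\le Bt.$$
By (3.1), $\mathcal C(\mu,1)$ holds for every $\mu\ge\lambda$.

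**Lemma 5.2.** *Let $\lambda\le\mu_0<\mu_1<\mu_2$ and $0<\alpha\le1$. Suppose that $v$ is differentiable at $\mu_1$ and $\mu_2$, with $v'(\mu_1)<v'(\mu_2)$. Then $\mathcal C(\mu_0,\alpha)$ implies $\mathcal C(\mu_2,2\alpha/3)$.*

*Proof.* Define $\delta$ and $u$ by
$$4\delta=v'(\mu_2)-v'(\mu_1),\qquad(\mu_1-\mu_0)\,\delta u=t^\alpha.$$
Apply Lemmas 3.1 and 3.2 with $T=u$ and a small fixed $\theta$. W.o.p., the following two facts hold at all relevant starting points.

- The error in (3.1) is at most $u^{0.6}$ for the tilts $\lambda$ and $\mu_2$.
- For $i=1,2$, each $\mu_i$-geodesic of duration $u$ has displacement within $\delta u$ of $uv'(\mu_i)$.

Note that $2u^{0.6}\le t^{2\alpha/3}$ for large $t$. If $t-s\le u$, the desired inequality follows from the first fact. If $y-x>\delta u$, it follows from $\mathcal C(\mu_0,\alpha)$. Assume that neither is the case.

Let $\gamma$ be a $\lambda$-geodesic on $[s,t]$ from $y$, and put $y'=\gamma(s+u)$. Let $\pi$ be a $\mu_1$-geodesic on $[s,s+u]$ from $y$, with endpoint $z$. Optimality of these two paths gives
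$$\xi_{s+u}(y')-\xi_{s+u}(z)\ge H_\lambda(\pi)-H_\lambda(\gamma|_{[s,s+u]})\ge(\mu_1-\lambda)(y'-z).$$
Comparing with $\mathcal C(\mu_0,\alpha)$, we find that $y'\le z+\delta u$. Hence $y'\le y+u(v'(\mu_1)+2\delta)$.

A $\mu_2$-geodesic on $[s,s+u]$ from $x$ ends at or to the right of $x+u(v'(\mu_1)+3\delta)\ge y'$. It therefore meets $\gamma$. Lemma 3.3 and the first fact give
$$\xi_s(y)-\xi_s(x)\le(\mu_2-\lambda)(y-x)+2u^{0.6}.\qquad∎$$

By Lemma 5.1, the support of $\nu$ has infinitely many points to the right of our compact set. So for every $k$ we can choose there differentiability points $\mu_0<\dots<\mu_{2k}$ with strictly increasing derivatives. Applying Lemma 5.2 a total of $k$ times gives, w.o.p.,
$$\xi_s(y+1)-\xi_s(y)\le C_k+t^{(2/3)^k}\qquad\text{for all }s\le t,\ |y|\le21t.$$

The argument did not use any symmetry of the sticking rule. Its mirror image, with tilts below $\lambda$, bounds $\xi_s(y)-\xi_s(y+1)$ in the same way. The same bounds hold around the source $x$ by translation invariance. Since $k$ is arbitrary, $\Gamma\prec1$. ∎

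## 6. Longitudinal fluctuations: proof of Theorem 1.3

### 6.1. Proof of Theorem 1.3(i)

Let $\eta=10^{-5}$ and $R\ge1$, and suppose that
$$\mathbb P(|\zeta(0)-m|>R)\le\eta.\tag{6.1}$$
We show that $R^4\ge c\,t\,p(t)$.

*Step 1: the starting points are localized.* By Proposition 2.2 and Markov's inequality, there is an integer $D\le CR^2/p(t)$ with $\mathbb P(\operatorname{diam}\mathcal S_0>D)\le2\eta$.

Let $k$ be the least integer with $\mathbb P(\min\mathcal S_0\le k)\ge\sqrt{2\eta}$. The events $\{\min\mathcal S_0\le k\}$ and $\{\max\mathcal S_0>k+D\}$ are increasing. By the Harris inequality, the second has probability at most $\sqrt{2\eta}$. Thus $\mathcal S_0\subset[k,k+D]$ with probability at least $1-2\sqrt{2\eta}$. Consequently,
$$\mathbb P(\mathcal S_0\cap\mathcal S_N\ne\emptyset)\le4\sqrt{2\eta}<0.02\qquad\text{for }N>D.\tag{6.2}$$

*Step 2: the optimal path is localized at every time.* Choose a path $\gamma$ attaining $\zeta(0)$. Let $a_s\le b_s$ be lower and upper quartiles of $\gamma(s)$, and put $N=b_s-a_s$. Consider two increasing events:

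- some path to $(t,0)$ of weight at least $m-R$ is at or to the right of $b_s$ at time $s$;
- some path to $(t,N)$ of weight at least $m-R$ is at or to the left of $b_s$ at time $s$.

Each has probability at least $1/4-\eta$. So with probability at least $(1/4-\eta)^2-\eta>0.06$, both occur and $\zeta(0)\le m+R$.

In that case the two paths meet, and we exchange their continuations. The new path to $(t,0)$ has weight at most $m+R$. Hence the new path to $(t,N)$ has weight at least $m-3R$, and its starting point lies in $\mathcal S_0\cap\mathcal S_N$. By (6.2), $b_s-a_s\le D$.

*Step 3: adding marks.* We finish in the spirit of Newman and Piza [19]. The deterministic region $\{(s,x):a_s\le x\le b_s\}$ has measure at most $t(D+1)$. The path $\gamma$ spends expected time at least $t/2$ in it, and hence time at least $t/4$ with probability at least $1/3$.

Add independent marks to this region at rate $\kappa=(t(D+1))^{-1/2}$. The likelihood ratio has second moment at most $\mathrm e$. By Cauchy–Schwarz, the new value of $\zeta(0)$ exceeds $m+R$ with probability at most $\sqrt{\mathrm e\eta}<0.01$.

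On the other hand, each added mark on $\gamma$ increases its weight by one. If $\kappa t\ge32R$, Chebyshev's inequality shows that the same probability is at least $(1/3-\eta)/2$. Hence $\kappa t<32R$, which gives $t\le CR^4/p(t)$.

*Step 4: from $\zeta$ to $\xi$.* Consider nonempty sequences of marks used by a path, and weigh each sequence without its last step. Let $Y(x)$ be the best weight among sequences whose first mark is in column $x$. Let $\tilde Y(x)$ be the best among those whose last mark is in column $x$.

The reflection $(s,x)\mapsto(t-s,-x)$ shows that $Y(x)$ and $\tilde Y(x)$ have the same law. If column $0$ has a mark, then
$$F_t=Y(0)+\max_ew_\lambda(e),\qquad\zeta(0)=\max_e\{\tilde Y(-e)+w_\lambda(e)\}.$$
So for large $t$, the bound $\mathbb P(|F_t-m|>R)\le\eta/4$ implies (6.1). This proves (i), uniformly on compact sets of tilts. ∎

### 6.2. Proof of Proposition 2.6

For $j\ge1$, put $S_j=\Sigma\,t^{2^{-j}}$. We show by induction that, for every fixed $A$,
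$$F_s^\mu-sv(\mu)\prec S_j\sqrt{1+s/t}\qquad\text{for }s\le t^A,\ \ |\mu-\lambda|\le(\tfrac12+2^{-j})\theta.\tag{6.3}$$
For $j=1$, this follows from Lemma 3.1.

Assume (6.3) for $j$, and let $|\mu-\lambda|\le(\frac12+2^{-j-1})\theta$. Lemma 3.2, with tilt increment $2^{-j-1}\theta$, gives
$$W_\mu(s)\prec s\nu_\theta(\lambda)+\theta^{-1}S_j\sqrt{1+s/t}\le2S_{j+1}^2(1+s/t).\tag{6.4}$$

Let $x=\lceil t^\varepsilon S_{j+1}^2(1+s/t)\rceil$. W.o.p., the geodesics from $0$ and from $x$ stay in two disjoint deterministic strips. So $\xi_{0,s}(0)$ and $\xi_{0,s}(x)$ agree w.o.p. with two independent, identically distributed variables. Hence
$$\|F_s-\mathbb EF_s\|_q\le\|\Delta_s(x)\|_q+o(1).$$
Since $\varepsilon$ is arbitrary, Corollary 2.5 gives $F_s-\mathbb EF_s\prec S_{j+1}\sqrt{1+s/t}$.

It remains to bound the mean. By (6.4) at time $2s$, w.o.p.
$$F_{2s}\le F_s+\max_{|y-sv'(\mu)|\le x}\xi_{s,2s}(y).$$
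Corollary 2.5 therefore gives $\mathbb EF_{2s}-2\mathbb EF_s\prec S_{j+1}\sqrt{1+s/t}$, for all $s$ up to any fixed power of $t$. For $s\le t^A$, choose $k$ with $2^k\asymp t^{2A}$ and write
$$sv-\mathbb EF_s=\sum_{i=0}^{k-1}2^{-i-1}\big(\mathbb EF_{2^{i+1}s}-2\mathbb EF_{2^is}\big)+2^{-k}\big(2^ksv-\mathbb EF_{2^ks}\big).$$
The sum is $\prec S_{j+1}\sqrt{1+s/t}$, and the last term is $O(1)$ by Lemma 3.1. This completes the induction.

Taking $s=t$ and $j$ arbitrarily large in (6.3) and (6.4) proves the proposition. ∎

### 6.3. Proof of Proposition 1.1 and of the upper bounds

The set $\mathcal T$ is the interior of the convex hull of the support of $\nu$. It is nonempty by Lemma 5.1. For the standard rules $v$ is even, so $0\in\mathcal T$.

Compare Proposition 2.6 with Theorem 1.3(i) at time $t=\theta^{-9/2}$. Since $\theta^{-1}=t^{2/9}$, we must have $t\nu_\theta(\lambda)\ge t^{1/2-o(1)}$. Thus, uniformly on compact subsets of $\mathcal T$,
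$$\nu_\theta(\lambda)\ge\theta^{5/2}\qquad\text{for small }\theta.\tag{6.5}$$
This proves Proposition 1.1.

Next let $M(\lambda)=1+\sup_{\theta>0}\nu_\theta(\lambda)/\theta$. By the Hardy–Littlewood maximal inequality, $|\{\lambda\in J:M(\lambda)>u\}|\le C/u$.

Apply Proposition 2.6 with $\theta=(tM(\lambda))^{-1/3}$ if $M(\lambda)\le\sqrt t$, and with $\theta=t^{-1/2}$ otherwise. In both cases,
$$\Sigma^3\le Ct\min\{M(\lambda),\sqrt t\}.$$
The right side is $O(t)$ for almost every $\lambda$, and its integral over $J$ is $O(t\log t)$. This proves Theorem 1.3(ii), the upper bound in Theorem 1.3(iii), and both upper bounds in Theorem 1.4. ∎

### 6.4. Conclusion of the proof of Theorem 1.3

It remains to prove the lower bound in (iii). Fix a small $\varepsilon>0$, and let $J'$ be the middle third of $J$. By (6.5), $\nu(J')>0$.

Call $\lambda$ *regular* if $\nu_{16\rho}(\lambda)\le(\log t)^2\nu_\rho(\lambda)$ for every dyadic $\rho\in[1/t,1]$. Partitioning $\mathbb R$ into intervals of length $\rho$ shows that this inequality fails, for a given $\rho$, on a set of $\nu$-measure $O((\log t)^{-2})$. So for large $t$, the regular points of $J'$ have $\nu$-measure at least $\nu(J')/2$.

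Fix such a point $\lambda$. Let $\theta$ be the smallest dyadic number with $t\theta^2\nu_\theta(\lambda)\ge t^{2\varepsilon}$. By (6.5) and the finiteness of $\nu$, we have $t^{-1/2}\le\theta\le t^{-1/5}$. Regularity gives
$$t^{2\varepsilon}\le t\theta^2\nu_\theta(\lambda)\le t\theta^2\nu_{8\theta}(\lambda)\le4t^{2\varepsilon}(\log t)^2.\tag{6.6}$$

Put $I=I_{3\theta}(\lambda)$ and $L=\lceil t^{3\varepsilon}\theta^{-2}\rceil$. Proposition 2.6, with radius $8\theta$, gives for $\mu\in I$
$$F_t^\mu-tv(\mu)\prec t^\varepsilon/\theta,\qquad W_\mu(t)<L/2\quad\text{w.o.p.}\tag{6.7}$$
By Proposition 2.3(b), $tv_L\ge\mathbb EF_t-1/t$ on $I$. Hence, on $I$,
$$v-v_L\le t^{3\varepsilon/2-1}/\theta\le\theta\nu_\theta(\lambda)/4.$$
Parts (a) and (c) of Proposition 2.3 now yield
$$\int_I\Big(\mathbb E\max_{0\le x<2L}\xi^\mu_{0,t}(x)-\mathbb EF_t^\mu\Big)d\mu\ \ge\ t\int_I(v_{2L}-v_L)\,d\mu-\frac{|I|}t\ \ge\ t^{-2\varepsilon}.\tag{6.8}$$

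Take a grid of spacing $\lceil t^{-6\varepsilon}\theta^{-2}\rceil$ in $[0,2L)$. It has at most $3t^{9\varepsilon}$ points. By Corollary 2.5, restricting the maximum to this grid changes its mean by at most $t^{-5\varepsilon/2}/\theta$. So the integrand on the left of (6.8) is at most $t^{5\varepsilon}\sigma_\mu(t)+t^{-5\varepsilon/2}/\theta$. It follows that
$$\int_I\sigma_\mu(t)\,d\mu\ge t^{-8\varepsilon}.\tag{6.9}$$
By Jensen's inequality and (6.6),
$$\int_I\sigma_\mu(t)^3\,d\mu\ge(6\theta)^{-2}t^{-24\varepsilon}\ge t^{1-28\varepsilon}\,\nu(I).$$

These intervals lie in $J$ and are centered at the regular points of $J'$. By the Besicovitch covering theorem, a subfamily with bounded overlap covers all those points. Summing over this subfamily gives $\int_J\sigma_\mu(t)^3d\mu\ge c\,t^{1-28\varepsilon}$. ∎

## 7. Roughness: proof of Theorem 1.2

### 7.1. The lower bound at polynomial times

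We deduce coalescence of geodesics from the BK inequality, a device used for solvable models in [4].

By Theorem 1.3(i), there are $c_1>0$, $R=t^{1/4-o(1)}$ and $a=a(t)$ such that
$$\mathbb P(F_t\le a)\ge c_1,\qquad\mathbb P(F_t\ge a+2R)\ge c_1.$$
Fix $k$ with $(1-c_1/2)^k\le c_1/4$, and let $N=\lfloor t^{1/2-\varepsilon}\rfloor$. By Corollary 2.5, $\max_{0\le y\le kN}|\Delta_t(y)|<R$ w.o.p.

Let $A$ be the increasing event that some path on $[0,t]$ starting in $[0,kN]$ has weight at least $a+R$. For large $t$, we have $\mathbb P(A)\le1-c_1/2$.

Fix $1\le x\le N$, and choose geodesics from $0,x,\dots,kx$. With probability at least $c_1-o(1)$, each of them guarantees $A$. Paths that do not meet use disjoint sets of marks. By the BK inequality, two of these geodesics therefore meet with probability at least $c_1/2$.

If two of them meet, then every geodesic starting between them meets one of the two. So two consecutive sources share an optimal endpoint. By translation invariance, $\mathbb P(M_x)\ge c_1/(2k)$.

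Sum (2.2) and use the monotonicity in (2.1). For all $x\ge1$, this gives
$$\mathbb E\Delta_t(x)^2\ge c\,p(t)\min\{x-1,N\}.$$
In particular, for large $x$,
$$\mathbb E\Delta_t(x)^2\ge x^{1-3\varepsilon}\qquad\text{whenever }x^2\le t\le x^{20}.\tag{7.1}$$

### 7.2. Conclusion of the proof of Theorem 1.2

Let $D_t^\mu(x)=\Delta_t^\mu(x)+\mu x$ for $x\ge0$. This is nondecreasing in $\mu$. Indeed, for almost every $\mu$, its derivative is the difference between the optimal endpoints from $x$ and from $0$, and these endpoints are ordered.

In what follows, $n$ is the large parameter. Put $\theta=n^{-1/10}$, and let $n\le T\le2n$ and $0\le x\le\sqrt n$. Let $\mu$ lie in a compact subset of $\mathcal T$. By Lemmas 3.1 and 3.2, w.o.p.:

- a $\mu$-geodesic on $[0,T]$ from $x$ is, at time $n$, to the left of $x+nv'(\mu+\theta/3)+n^{0.61}$;
- a $(\mu+\theta)$-geodesic on $[0,n]$ from $0$ ends to the right of $nv'(\mu+2\theta/3)-n^{0.61}$.

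By (6.5), the two derivatives differ by at least $\theta^3=n^{-0.3}$. So the two geodesics meet. Lemma 3.3 and the mirror argument give, w.o.p.,
$$D_n^{\mu-\theta}(x)\le D_T^\mu(x)\le D_n^{\mu+\theta}(x).$$

Iterate this over the scales $2^in$. The failure probabilities are summable, and the changes of tilt add up to at most $\vartheta=15n^{-1/10}$. Hence, for each $T\ge n$,
$$D_n^{\lambda-\vartheta}(x)\le D_T^\lambda(x)\le D_n^{\lambda+\vartheta}(x)\tag{7.2}$$
with probability $1-O(n^{-K})$, uniformly in $T$. The variable $D_n^\lambda(x)$ lies between the same two bounds, and their difference has mean $2\vartheta x$.

*Convergence.* By (7.2), $D_T^\lambda(x)$ is Cauchy in probability as $T\to\infty$. By translation invariance, the same holds for every increment. This proves (i).

*Upper bound.* Let $u\ge x^{\varepsilon/2}$ be large, and put $n=(ux)^{10}$. Then $n$ is at most a fixed power of $u$. If $T\le n$, apply Corollary 2.5 directly. If $T>n$, apply it to the two outer terms in (7.2), noting that $\vartheta x\le15$. In both cases,
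$$\mathbb P\big(|\Delta_T(x)|>u\sqrt x\big)=O(u^{-K})$$
for every $K$, uniformly in $T$ and $x$. Integrating gives the upper bound in (ii).

*Lower bound.* By (7.1), we may assume that $T>n=x^{20}$. By (7.2), $|\Delta_T(x)-\Delta_n(x)|$ is w.o.p. bounded by a variable of mean $30/x$. By the upper bound just proved, it is also $\prec\sqrt x$. Its second moment is therefore $o(1)$, and (7.1) at time $n$ gives the lower bound at time $T$.

Both bounds pass to the limit $T\to\infty$ by uniform integrability. ∎

## 8. Transversal fluctuations: proof of Theorem 1.4

The upper bounds were proved in Section 6.3. For the lower bound, take an interval $I=I_{3\theta}(\lambda)$ from Section 6.4 and a tilt $\mu\in I$. Put
$$S=t^{2\varepsilon}/\theta,\qquad\overline W_\mu=1+\mathbb EW_\mu(t),\qquad x=\Big\lceil S\,\overline W_\mu^{1/2}\Big\rceil.$$

Let $Y=F_t^\mu-tv(\mu)$. By (6.7), $|Y|\le S$ w.o.p. Define $\tilde Y$ in the same way using only paths in the strip $\{(s,y):|y-sv'(\mu)|<x/2\}$, and then truncate it to $[-S,S]$. Markov's inequality gives
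$$\|Y-\tilde Y\|_2\le2S\,\mathbb P(W_\mu(t)\ge x/2)^{1/2}+1\le C\sqrt x.$$

The translate of $\tilde Y$ by $x$ sites is independent of $\tilde Y$. Hence, by Corollary 2.5,
$$\sigma_\mu(t)\le\|\Delta_t(x)\|_2+3\|Y-\tilde Y\|_2\le t^\varepsilon\sqrt x.$$
Rearranging, we get $\overline W_\mu^{1/2}\ge t^{-5\varepsilon}\theta\,\sigma_\mu(t)^2$. By (6.9), Jensen's inequality and (6.6),
$$\int_I\overline W_\mu^{3/2}\,d\mu\ge t^{-15\varepsilon}\theta^3(6\theta)^{-5}t^{-48\varepsilon}\ge t^{1-67\varepsilon}\,\nu(I).$$
Summing over the covering from Section 6.4 gives $\int_J\overline W_\mu^{3/2}d\mu\ge c\,t^{1-67\varepsilon}$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎
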